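\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\usepackage[a4paper]{geometry}

\DeclareMathOperator{\Tr}{Tr}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\jap}[1]{\langle#1\rangle}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\calA}{\mathcal A}
\newcommand{\calC}{\mathcal C}
\newcommand{\calD}{\mathcal D}
\newcommand{\calG}{\mathcal G}
\newcommand{\calL}{\mathcal L}
\newcommand{\calS}{\mathcal S}
\newcommand{\calZ}{\mathcal Z}
\newcommand{\wO}{\widetilde O}
\newcommand{\eps}{\varepsilon}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}

\title[Eigenvalue clusters for convex domains]{Eigenvalue clusters and the Weyl remainder for smooth convex planar domains}
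\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that for a Baire generic smooth strictly convex planar domain, the remainder in the two-term Weyl law is not $O(\sqrt\lambda/(\log\lambda)^{B})$, where $B$ is an absolute constant. In particular, the remainder admits no power saving. This holds for the Dirichlet condition and for all bounded Robin coefficients at once. The large remainder is caused by eigenvalue clusters which are, up to logarithms, as large as those of the hemisphere.
\end{abstract}

\maketitle

\section{Introduction and main result}

\subsection{The Weyl remainder}
Let $\calC$ be the set of bounded convex domains $\Omega\subset\R^2$ with $C^\infty$ boundary of positive curvature. Support functions identify $\calC$ with an open subset of $C^\infty(\mathbb S^1)$, and in this topology $\calC$ is a Baire space. For $\Omega\in\calC$, let $H$ be the operator in $L^2(\Omega)$ with the quadratic form
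$$
h(u)=\int_\Omega\abs{\nabla u}^2+\int_{\partial\Omega}\sigma\abs{u}^2,
$$
where $\sigma\in L^\infty(\partial\Omega)$ is real. The form domain is either $W^1_2(\Omega)$ (the \emph{Robin case}, which includes the Neumann case $\sigma=0$) or its subspace of functions vanishing on $\partial\Omega$ (the \emph{Dirichlet case}). Let $N(\lambda)$ be the number of eigenvalues of $H$ not exceeding $\lambda$. We define $R(\lambda)$ by
\begin{equation}\label{a1}
N(\lambda)=\frac{\abs{\Omega}}{4\pi}\lambda\pm\frac{\abs{\partial\Omega}}{4\pi}\sqrt\lambda+R(\lambda),
\end{equation}
with the plus sign in the Robin case and the minus sign in the Dirichlet case.

For the Dirichlet and Neumann conditions, $R(\lambda)=O(\sqrt\lambda)$ \cite{Seeley}. Ivrii \cite{Ivrii} proved that $R(\lambda)=o(\sqrt\lambda)$ if the periodic billiard trajectories have measure zero. For the disk there is a \emph{power saving},
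\begin{equation}\label{a2}
R(\lambda)=O(\lambda^{1/2-\eps})\quad\text{for some }\eps>0;
\end{equation}
see \cite{KF,CdV}. Lazutkin and Terman \cite{LT} showed that no single $\eps$ works for all convex domains. This leaves the question whether \eqref{a2} holds for every smooth domain, or at least for a generic one, with $\eps$ depending on the domain. To our knowledge this question has remained open. We answer it in the negative, and we determine the generic size of $R(\lambda)$ up to a power of $\log\lambda$.

Our starting point is a statement about clusters.

\begin{theorem}\label{thm.a1}
There are an absolute constant $A$ and a dense set $\calD\subset\calC$ with the following property. Let $\Omega\in\calD$, $S>0$ and $k_0\geq k_*(\Omega,S)$. Then there is $k\in[k_0,k_0+1]$ such that the interval
$$
\Lambda_k=\bigl[k^2-\sqrt k\,(\log k)^A,\ k^2+\sqrt k\,(\log k)^A\bigr]
$$
contains at least $k(\log k)^{-A}$ eigenvalues of $H$, both in the Dirichlet case and in the Robin case with any $\norm{\sigma}_{L^\infty}\leq S$.
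\end{theorem}

\subsection{Main result}

\begin{theorem}\label{thm.a2}
There are an absolute constant $B$ and a dense $G_\delta$ set $\calG\subset\calC$, containing $\calD$, such that the following holds in the Dirichlet case and in the Robin case with any bounded $\sigma$.
\begin{enumerate}[\rm (i)]
\item For every $\Omega\in\calG$,
$$
\limsup_{\lambda\to\infty}\frac{R(\lambda)}{\sqrt\lambda\,(\log\lambda)^{-B}}=+\infty,
\qquad
\liminf_{\lambda\to\infty}\frac{R(\lambda)}{\sqrt\lambda\,(\log\lambda)^{-B}}=-\infty.
$$
\item For every $\Omega\in\calD$ and all sufficiently large $\lambda$,
$$
\frac1\lambda\int_\lambda^{2\lambda}\abs{R(t)}\,dt\geq\frac{\sqrt\lambda}{(\log\lambda)^B}.
$$
\end{enumerate}
\end{theorem}

\subsection{Discussion}
A generic domain has only countably many periodic billiard trajectories \cite{PS}. So for a generic $\Omega\in\calC$, with the Dirichlet or Neumann condition, $R(\lambda)$ is $o(\sqrt\lambda)$ but is not $O(\sqrt\lambda(\log\lambda)^{-B})$. On closed manifolds, dynamical assumptions are known to yield logarithmic gains in Weyl's law \cite{Berard,CG}. Theorem~\ref{thm.a2} shows that for generic convex domains no gain beyond a fixed power of the logarithm is possible.

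The word ``generic'' is used only in the sense of Baire category. We have not optimised $A$ and $B$, and we do not treat real analytic boundaries. The eigenvalues in $\Lambda_k$ need not coincide; for exact multiplicities in planar domains see \cite{CLZ}.

\subsection{Related results}
The closest earlier work is \cite{LT}, which gives, for each $\eps>0$, a convex domain violating \eqref{a2} with that $\eps$. Eswarathasan, Polterovich and Toth \cite{EPT} obtained a lower bound of order $\lambda^{1/4}$ for the average of $\abs{R}$ for a class of smooth domains which includes ellipses and domains of constant width. This bound should be compared with Theorem~\ref{thm.a2}(ii).

On the dynamical side, Callis \cite{Callis} proved the density of convex domains with a periodic orbit whose return map is tangent to the identity to any prescribed finite order. An orbit with a fixed order of tangency is a natural source of lower bounds $\lambda^{1/2-\eps}$. To lose only logarithms we need tangency of order $n\asymp\log\lambda$, with the period and the size of the neighbourhood controlled by powers of $n$. We therefore give a direct construction and do not use \cite{Callis}.

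The idea of linearising a billiard map by choosing the Taylor coefficients of the boundary is due to Treschev \cite{Treschev}; see also \cite{WZ}. We work in the Lagrangian form used by Levi and Moser \cite{LM}. The Gaussian beams of Section~\ref{sec.d} are classical \cite{BB,Ralston}.

\subsection{Comparison with the hemisphere}
Our clusters are analogous to those in the work of Pushnitski and Wigman \cite{PW} on the Robin Laplacian on the hemisphere. There the $\ell$'th cluster has $\ell+1$ eigenvalues and width $O(\sqrt\ell)$; Theorem~\ref{thm.a1} reproduces both orders up to logarithms. It is shown in \cite{PW} that the splitting of a cluster is governed by the compression of the boundary perturbation to the degenerate eigenspace. This compression sees only the even part of the perturbation, and the rest of the problem is controlled by a reduced resolvent.

A similar structure appears in our construction, at the level of rays. The unknown is the profile $v$ of a small piece of the boundary. The linearised equation for closed rays has a large kernel, and the compression of the perturbation to this kernel sees only the even part of $v$. We invert the compression, and choose $v$ so that the degeneracy is not split up to order $n$. This is done in Lemmas~\ref{lma.c1} and~\ref{lma.c2}.

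\section{Definitions and key steps of the proof}

\subsection{Summary}
We perturb a given domain twice. The first perturbation creates a one-parameter family of periodic trajectories. The second creates, for a sequence of values of $n$, a two-parameter family of closed polygons which obey the reflection law up to an error of about $2^{-n}$. Gaussian beams along these polygons, with $n\asymp\log k$, give almost $k$ independent quasimodes with the same frequency $k$.

\subsection{Notation and preliminaries}
The letters $C,c$ denote positive constants which may depend on the domain but not on $n$ or $k$. We write $\wO(a)$ for a quantity bounded by $a(\log k)^{C_0}$ for all large $k$, where the exponent $C_0$ is \emph{absolute}. We fix a smooth cutoff $0\leq\chi\leq1$, equal to $1$ on $[-\frac23,\frac23]$ and supported in $(-\frac34,\frac34)$.

Let $e^\perp$ be the vector $e$ rotated by $\pi/2$. On $\partial\Omega$, let $\tau$ be the counterclockwise unit tangent, $\nu=\tau^\perp$ the inward normal, and $\kappa$ the curvature. An oriented line through a point $z$ with direction $e=(\cos\phi,\sin\phi)$ has coordinates $(\phi,\varrho)$, where $\varrho=e^\perp\cdot z$.

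Consider a closed polygon with vertices $z_j\in\partial\Omega$, and write $z_{j+1}-z_j=L_je_j$ with $L_j>0$, $\abs{e_j}=1$. Define the angles $\theta_j^\pm\in(0,\pi)$ at $z_j$ by
$$
e_{j-1}=\tau\cos\theta_j^--\nu\sin\theta_j^-,\qquad e_j=\tau\cos\theta_j^++\nu\sin\theta_j^+.
$$
The reflection law reads $\theta_j^+=\theta_j^-$. If $z_j$ moves with velocity $\tau$, then the length of the polygon changes at the rate
\begin{equation}\label{b1}
\cos\theta_j^--\cos\theta_j^+.
\end{equation}

\subsection{Periodic arcs}
We say that $\Omega\in\calC$ has a \emph{periodic arc} if it has a periodic billiard trajectory with distinct vertices $z_0^0,\dots,z_{q-1}^0$, $q\geq3$, placed in this cyclic order on $\partial\Omega$, such that:
\begin{enumerate}[(a)]
\item The curve $\partial\Omega$ is analytic near each $z_j^0$.
\item For $z,z'\in\R^2$ near $z_0^0$ there is a ray from $z$ to $z'$, reflected successively near $z_1^0,\dots,z_{q-1}^0$, which depends analytically on $(z,z')$ and is the given trajectory for $z=z'=z_0^0$. We denote its length by $\Phi(z,z')$.
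\item If $\gamma(x)$ parameterises $\partial\Omega$ near $z_0^0=\gamma(0)$, then $\Phi(\gamma(x),\gamma(x))$ is constant and $\partial_x\partial_{x'}\Phi(\gamma(x),\gamma(x'))\neq0$.
\end{enumerate}
By the first variation formula, $\nabla_z\Phi=-e_{\rm out}$ and $\nabla_{z'}\Phi=e_{\rm in}$, where $e_{\rm out}$ and $e_{\rm in}$ are the initial and final directions of the ray.

\begin{theorem}\label{thm.b1}
The domains with a periodic arc are dense in $\calC$.
\end{theorem}

\subsection{Almost periodic polygons}
From now on $n$ runs over the numbers $2^l+1$, $l\in\mathbb N$, and
$$
m=2n^4,\qquad\mu=2\pi/m.
$$
We say that $\Omega\in\calC$ has \emph{property} (P) if there are distinct points $z_0^0,\dots,z_{q-1}^0$, $q\geq3$, in cyclic order on $\partial\Omega$, with the following property. For every large $n$ there is a family of closed polygons with vertices $z_j(\zeta)\in\partial\Omega$, $j\in\Z/qm\Z$, depending smoothly on a point $\zeta\in\mathbb C$, $\abs{\zeta}\leq\frac12$, such that:
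\begin{enumerate}[(P1)]
\item $z_{j+q}(\zeta)=z_j(e^{i\mu}\zeta)$ and $\abs{\nabla z_j}\leq C$. Moreover, $z_j(\zeta)-z^0_{j\bmod q}\to0$ uniformly as $n\to\infty$.
\item $\abs{\theta_j^+-\theta_j^-}+\abs{\nabla(\theta_j^+-\theta_j^-)}\leq Cn2^{-n}$.
\item The coordinates $\mathfrak l(\zeta)=(\phi,\varrho)$ of the line from $z_0(\zeta)$ to $z_1(\zeta)$ satisfy
$$
\abs{\mathfrak l(\zeta)-\mathfrak l(\zeta')}\geq n^{-5}\abs{\zeta-\zeta'},\qquad\abs{\det\nabla\mathfrak l}\geq n^{-5}.
$$
\end{enumerate}
Here gradients are taken in $(\Re\zeta,\Im\zeta)$. The central step of the proof is the following statement.

\begin{theorem}\label{thm.b2}
Every domain with a periodic arc is a limit in $\calC$ of domains with property {\rm(P)}.
\end{theorem}

\subsection{Quasimodes}

\begin{theorem}\label{thm.b3}
Let $\Omega$ have property {\rm(P)}. For every large $k_0$ there are $k\in[k_0,k_0+1]$, a finite set $\calZ$ with $k/\#\calZ=\wO(1)$, and two families $\{u_\zeta\}_{\zeta\in\calZ}\subset C^\infty(\overline\Omega)$, each of which satisfies
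\begin{gather}
\Bigl\lVert\sum_{\zeta}a_\zeta u_\zeta\Bigr\rVert_{L^2(\Omega)}^2\geq c\sum_\zeta\abs{a_\zeta}^2\quad\text{for all }a_\zeta\in\mathbb C,\label{b2}\\
\norm{(\Delta+k^2)u_\zeta}_{L^2(\Omega)}=\wO(\sqrt k).\label{b3}
\end{gather}
The functions of the first family vanish on $\partial\Omega$. Those of the second family satisfy
\begin{equation}\label{b4}
\norm{u_\zeta}_{L^2(\partial\Omega)}+\norm{\partial_\nu u_\zeta}_{L^2(\partial\Omega)}=\wO(1).
\end{equation}
\end{theorem}

\subsection{Proof of Theorem~\ref{thm.a1}}
Let $\calD$ be the set of domains with property (P). It is dense by Theorems~\ref{thm.b1} and~\ref{thm.b2}. We use the first family of Theorem~\ref{thm.b3} in the Dirichlet case, and the second in the Robin case.

Put $w=\sqrt k(\log k)^A$, and let $\mathbf P$ be the spectral projection of $H$ for $\Lambda_k$. For $u=u_\zeta$ set $u^\perp=(I-\mathbf P)u$ and $v=(H-k^2)^{-1}u^\perp$, where the inverse is taken on the range of $I-\mathbf P$. By the spectral theorem,
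$$
\norm{v}\leq w^{-1}\norm{u^\perp},\qquad h(v)\leq2k^2w^{-2}\norm{u^\perp}^2.
$$
The trace inequality $\norm{v}_{L^2(\partial\Omega)}^2\leq C\norm{v}(\norm{v}+\norm{\nabla v})$ first gives $\norm{\nabla v}^2\leq2h(v)+C_S\norm{v}^2$, and then
$$
\norm{v}_{L^2(\partial\Omega)}\leq C_S\sqrt k\,w^{-1}\norm{u^\perp}.
$$
By Green's formula,
$$
\norm{u^\perp}^2=h(u,v)-k^2\jap{u,v}=-\jap{(\Delta+k^2)u,v}+\int_{\partial\Omega}(\sigma u-\partial_\nu u)\overline v.
$$
The last integral vanishes in the Dirichlet case. Hence $\norm{u^\perp}=\wO(\sqrt k/w)$, by \eqref{b3} and \eqref{b4}. For a sufficiently large absolute constant $A$ and $k\geq k_*(\Omega,S)$, we get $\norm{u^\perp}^2\leq c/2$, with $c$ as in \eqref{b2}.

Define $U:\mathbb C^{\calZ}\to L^2(\Omega)$ by $Ua=\sum a_\zeta u_\zeta$. The kernel of $\mathbf PU$ has dimension at least $\#\calZ-\operatorname{rank}\mathbf P$. On this kernel $\norm{(I-\mathbf P)Ua}^2\geq c\norm{a}^2$. Computing the Hilbert--Schmidt norm of $(I-\mathbf P)U$, we find
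$$
c\,(\#\calZ-\operatorname{rank}\mathbf P)\leq\sum_\zeta\norm{u_\zeta^\perp}^2\leq\tfrac c2\,\#\calZ.
$$
Thus $\operatorname{rank}\mathbf P\geq\#\calZ/2$. After increasing $A$ if necessary, this is at least $k(\log k)^{-A}$. \qed

\subsection{Proof of Theorem~\ref{thm.a2}}
We take $B=2A+2$.

\emph{Step 1: the average.}
Let $\Omega\in\calD$, let $k$ and $w$ be as above, and put $M=k(\log k)^{-A}$. The sum of the two explicit terms in \eqref{a1} has a bounded derivative for $\lambda\geq1$. Choose $c_0>0$ small in terms of this bound. For $k^2-w-c_0M\leq t<k^2-w$, the interval $(t,t+2w+c_0M]$ contains $\Lambda_k$, and so
$$
R(t+2w+c_0M)-R(t)\geq M/2.
$$
Integration in $t$ gives $\int_{k^2-k}^{k^2+k}\abs{R}\geq c_0M^2/2$. Now let $k_0$ run over the multiples of $3$. The intervals $[k^2-k,k^2+k]$ are disjoint, and at least $c\sqrt\lambda$ of them lie in $[\lambda,2\lambda]$. So for all large $\lambda$, uniformly over $\norm{\sigma}_{L^\infty}\leq S$,
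\begin{equation}\label{b5}
\frac1\lambda\int_\lambda^{2\lambda}\abs{R(t)}\,dt\geq2\sqrt\lambda\,(\log\lambda)^{-2A-1}.
\end{equation}
This proves (ii).

\emph{Step 2: the category argument.}
Fix an integer $S\geq2$, a domain $\Omega\in\calD$, and $\lambda>S$ satisfying \eqref{b5}. If $\Omega'\to\Omega$ in $\calC$, there are diffeomorphisms $\Psi:\overline\Omega\to\overline{\Omega'}$ tending to the identity in $C^1$. Pull back the quadratic form and apply the min-max principle and the trace inequality. This shows that the $j$'th eigenvalues for $(\Omega',\sigma')$ and for $(\Omega,\sigma'\circ\Psi)$ differ by $o(1)$, for each $j$, uniformly over $\norm{\sigma'}_{L^\infty}\leq S$. The number of eigenvalues below $3\lambda$ is uniformly bounded, by comparison with $\sigma=-S$.

It follows that \eqref{b5}, with the factor $2$ on the right removed, holds on a neighbourhood of $\Omega$. It holds there in the Dirichlet case and for all coefficients bounded by $S$. Let $\mathcal U_S$ be the union of these neighbourhoods over $\Omega\in\calD$, and put $\calG=\bigcap_S\mathcal U_S$. This is a $G_\delta$ set containing $\calD$. For $\Omega\in\calG$ and any of our boundary conditions, the weakened form of \eqref{b5} holds along a sequence $\lambda\to\infty$.

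\emph{Step 3: both signs.}
In the Dirichlet case, and in the Robin case with constant $\sigma$, one has \cite{BG}
$$
\Tr e^{-H/\lambda}=\frac{\abs{\Omega}\lambda}{4\pi}\pm\frac{\abs{\partial\Omega}\sqrt\lambda}{8\sqrt\pi}+O(1),\qquad\lambda\to\infty,
$$
with the signs as in \eqref{a1}. By monotonicity in $\sigma$, this extends to every bounded $\sigma$. Equivalently, $\lambda^{-1}\int_0^\infty R(t)e^{-t/\lambda}dt=O(1)$. By Step 2, the positive and negative parts of $R$ therefore both satisfy
$$
\frac1\lambda\int_0^\infty R_\pm(t)e^{-t/\lambda}\,dt\geq c\sqrt\lambda\,(\log\lambda)^{-2A-1}
$$
along a sequence $\lambda\to\infty$. Hence neither of them is $O(\sqrt t(\log t)^{-2A-2})$, which proves (i). \qed

\subsection{The structure of the rest of the paper}
Theorem~\ref{thm.b2} is proved in Section~\ref{sec.c}, and Theorem~\ref{thm.b3} in Section~\ref{sec.d}. Theorem~\ref{thm.b1} rests on a classical normal form; its proof is given in the Appendix.

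\section{Shaping the boundary: proof of Theorem~\ref{thm.b2}}\label{sec.c}

\subsection{The length functional}
Let $\Omega$ have a periodic arc, and let $S_0(x,x')=\Phi(\gamma(x),\gamma(x'))$ and $L=S_0(x,x)$. By (c), we can choose the analytic parameter $x$ so that
$$
\partial_x\partial_{x'}S_0(x,x)=-\epsilon,\qquad\epsilon\in\{1,-1\}.
$$
Let $W$ be a primitive of $(\partial_{x'}S_0)(x,x)$. Then
$$
S_0(x,x')=L+W(x')-W(x)+\tfrac\epsilon2(x'-x)^2+O(\abs{x'-x}^3).
$$
For the closed ray through $\gamma(x)$, the vector $e_{\rm in}-e_{\rm out}$ is non-zero and normal to $\partial\Omega$. Let $\nu_0(x)$ be the analytic normal field with $\nu_0\cdot(e_{\rm in}-e_{\rm out})=-\epsilon$. Put
$$
G(x,x',y,y')=\epsilon\bigl[\Phi\bigl(\gamma(x)+y\nu_0(x),\gamma(x')+y'\nu_0(x')\bigr)-L-W(x')+W(x)\bigr].
$$
This function is holomorphic near $0\in\mathbb C^4$, and
\begin{equation}\label{c1}
G=\tfrac12(x'-x)^2-y+O\bigl(\abs{x'-x}^3+\abs{x'-x}\abs{y}+\abs{y}^2+\abs{y'-y}\bigr).
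\end{equation}

For $n=2^l+1$, set $x_n=1/l$ and $\delta=\delta_n=l^{-3}$. Near $x_n$ we will replace the boundary by the curve
\begin{equation}\label{c2}
X\mapsto\gamma(x)+\delta^2\mu^2v(X)\nu_0(x),\qquad x=x_n+\delta X,
\end{equation}
where $v$ is a polynomial to be chosen. Define
$$
\calL(X,P,V,T)=\frac{G\bigl(x_n+\delta X,\ x_n+\delta(X+\mu P),\ \delta^2\mu^2V,\ \delta^2\mu^2(V+\mu T)\bigr)}{\delta^2\mu^2}.
$$
By \eqref{c1},
\begin{equation}\label{c3}
\calL=\tfrac12P^2-V+\mu K,
\end{equation}
where $K$ is holomorphic in the polydisc of radius $10$ and bounded there uniformly for large $n$.

Take points of the curve \eqref{c2} with parameters $X_r$, $r\in\Z/m\Z$, and join consecutive points by the rays from (b). The terms with $W$ telescope, so the resulting closed polygon has length
\begin{equation}\label{c4}
mL+\epsilon\delta^2\mu^2\sum_r\calL\Bigl(X_r,\frac{X_{r+1}-X_r}\mu,v(X_r),\frac{v(X_{r+1})-v(X_r)}\mu\Bigr).
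\end{equation}
We look for points of the form $X_r=X(e^{ir\mu}\zeta)$, with a real function $X(\zeta)$. Put
$$
Df(\zeta)=\frac{f(e^{i\mu}\zeta)-f(\zeta)}\mu,\qquad D^*f(\zeta)=\frac{f(e^{-i\mu}\zeta)-f(\zeta)}\mu.
$$
The derivative of the sum in \eqref{c4} with respect to $X_r$ is $E(e^{ir\mu}\zeta)$, where
$$
E=\calL_X+D^*\calL_P+v'(X)\bigl(\calL_V+D^*\calL_T\bigr).
$$
Here the partial derivatives of $\calL$ are evaluated at $(X,DX,v(X),D(v(X)))$. By \eqref{c3},
\begin{equation}\label{c5}
E=D^*DX-v'(X)+\mu F,\qquad F=K_X+D^*K_P+v'(X)\bigl(K_V+D^*K_T\bigr).
\end{equation}
Our aim is to make $E$ exponentially small.

\subsection{An algebra of power series}
Let $\calA$ be the Banach algebra of real-valued series $f=\sum_{a,b\geq0}f_{ab}\zeta^a\overline\zeta{}^b$ with the norm $\norm{f}=\sum\abs{f_{ab}}$. Let $\calA_n$ be the subspace of polynomials of degree at most $n$, and let $J_n:\calA\to\calA_n$ be the truncation. We have
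$$
\norm{J_n(fg)}\leq\norm{J_nf}\norm{J_ng},\qquad\norm{\Re\zeta}=1,\qquad\norm{D\Re\zeta}\leq1.
$$
The operators $D$ and $D^*$ are diagonal in the basis of monomials. Their norms are at most $n$ on $\calA_n$ and at most $2/\mu$ on $\calA$. Further,
$$
D^*D\,\zeta^a\overline\zeta{}^b=\omega_{a-b}^2\,\zeta^a\overline\zeta{}^b,\qquad\omega_d=\frac2\mu\sin\frac{d\mu}2.
$$
Let $\Pi$ be the projection which keeps the monomials with $a-b=\pm1$. For $\abs{d}\leq n$ we have $\omega_d^2=d^2(1+O(n^{-6}))$. So on $\calA_n$, for large $n$, the kernel of $D^*D-\omega_1^2$ is the range of $\Pi$, and the reduced resolvent satisfies
\begin{equation}\label{c6}
\norm{(D^*D-\omega_1^2)^{-1}(I-\Pi)}\leq2.
\end{equation}

\subsection{Inverting the compression}
We consider triples $(f,p,\beta)$, where $f\in\calA_n$, $\Pi f=0$, and
$$
p(X)=\sum_{a=0}^{(n-1)/2}p_aX^{2a+1},\qquad\beta(t)=\sum_{a=0}^{(n-1)/2}\beta_at^a
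$$
are real polynomials. The norm of a triple is $\norm{f}+\norm{p}+\norm{\beta}$, where $\norm{p}=\sum\abs{p_a}$ and $\norm{\beta}=\sum\abs{\beta_a}$.

\begin{lemma}\label{lma.c1}
For large $n$, the map
$$
\mathcal M(f,p,\beta)=(D^*D-\omega_1^2)f-p(\Re\zeta)-\beta(\abs{\zeta}^2)\Im\zeta
$$
is a bijection onto $\calA_n$, and $\norm{\mathcal M^{-1}}\leq C\sqrt n$.
\end{lemma}

\begin{proof}
Consider the equation $\mathcal M(f,p,\beta)=g$. The functions $\abs{\zeta}^{2a}\Re\zeta$ and $\abs{\zeta}^{2a}\Im\zeta$, with $0\leq a\leq(n-1)/2$, form a basis of $\Pi\calA_n$. By the binomial formula,
$$
\Pi(\Re\zeta)^{2a+1}=4^{-a}\binom{2a+1}{a}\abs{\zeta}^{2a}\Re\zeta,\qquad4^{-a}\binom{2a+1}{a}\geq\frac c{\sqrt{a+1}}.
$$
Applying $\Pi$ to the equation therefore determines $p$ and $\beta$ uniquely, with $\norm{p}+\norm{\beta}\leq C\sqrt n\norm{g}$. Applying $I-\Pi$ and using \eqref{c6} then determines $f$, with $\norm{f}\leq2(\norm{g}+\norm{p})$.
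\end{proof}

\subsection{Solving the equation to order $n$}

\begin{lemma}\label{lma.c2}
For large $n$ there are $f$ and $p$ as above, with $\norm{f}+\norm{p}\leq n^{-2}$, such that for
\begin{equation}\label{c7}
X=\Re\zeta+f,\qquad v(X)=\tfrac12\omega_1^2X^2+\int_0^Xp(t)\,dt
\end{equation}
we have $\abs{E}+\abs{\nabla E}\leq Cn2^{-n}$ on the disk $\abs{\zeta}\leq\frac12$.
\end{lemma}

\begin{proof}
\emph{Step 1: bounds.}
Let $(f,p,\beta)$ have norm at most $n^{-2}$, and define $X$ and $v$ by \eqref{c7}. Then $\norm{X}\leq1+n^{-2}$, and each of $DX$, $D^*DX$, $v(X)$, $v'(X)$ has norm at most $2$. The inequality $\norm{D(X^a)}\leq a\norm{X}^{a-1}\norm{DX}$ gives $\norm{D(v(X))}\leq4$.

By Cauchy's estimates, the Taylor series of the first derivatives of $K$ converge absolutely on the polydisc of radius $5$, uniformly in $n$. Hence $K_X,K_P,K_V,K_T$ in \eqref{c5} are bounded in $\calA$. It follows that
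\begin{equation}\label{c8}
\norm{J_nF}\leq Cn,\qquad\norm{E}\leq C.
\end{equation}
We also have $\norm{p(X)-p(\Re\zeta)}\leq Cn\norm{p}\norm{f}\leq Cn^{-3}$.

\emph{Step 2: a modified equation.}
We first solve
\begin{equation}\label{c9}
J_nE=\beta(\abs{\zeta}^2)\Im\zeta.
\end{equation}
Since $(D^*D-\omega_1^2)\Re\zeta=0$, this is the fixed point equation
$$
(f,p,\beta)=\mathcal M^{-1}J_n\bigl[p(X)-p(\Re\zeta)-\mu F\bigr].
$$
Recall that $\mu=\pi n^{-4}$. By Step 1 and Lemma~\ref{lma.c1}, the right hand side has norm at most $Cn^{-5/2}\leq n^{-2}$. It is continuous on the finite dimensional ball of radius $n^{-2}$, so Brouwer's theorem gives a solution.

\emph{Step 3: $\beta$ vanishes.}
Write $\zeta=re^{i\vartheta}$. The $\vartheta$-derivative of $\calL(X,DX,v(X),D(v(X)))$ has zero integral over each circle. On such a circle $D^*$ is the adjoint of $D$, and so
$$
\int_0^{2\pi}E\,\partial_\vartheta X\,d\vartheta=0.
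$$
Here $E=\beta(r^2)\Im\zeta+O(r^{n+1})$ by \eqref{c9}, and $\partial_\vartheta X=-\Im\zeta+\partial_\vartheta f=O(r)$. Since $\Pi f=0$, the function $\partial_\vartheta f$ is orthogonal to $\Im\zeta$ on each circle. Thus $r^2\beta(r^2)=O(r^{n+2})$ as $r\to0$. The left hand side is a polynomial of degree at most $n+1$, so $\beta=0$.

Therefore $E$ contains only monomials of degree greater than $n$. Together with $\norm{E}\leq C$, this gives the required bound.
\end{proof}

\subsection{Proof of Theorem~\ref{thm.b2}}
Let $v_n$ be the polynomial given by Lemma~\ref{lma.c2}. Define a new boundary near $z_0^0$ by
$$
\widetilde\gamma(x)=\gamma(x)+\nu_0(x)\sum_{n\geq n_0}\delta_n^2\mu^2\,(\chi v_n)\Bigl(\frac{x-x_n}{\delta_n}\Bigr),\qquad\mu=\pi n^{-4}.
$$
For large $n_0$ the summands have disjoint supports. The coefficients of $v_n$ are bounded, so $\chi v_n$ is bounded in each $C^r$. The summand with $n=2^l+1$ therefore has $C^r$ norm $O(l^{3r}2^{-8l})$. Thus $\widetilde\gamma$ is smooth and tends to $\gamma$ in $C^\infty$ as $n_0\to\infty$. In particular, for large $n_0$ the new domain belongs to $\calC$, and its boundary is unchanged near $z_1^0,\dots,z_{q-1}^0$.

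For $\abs{\zeta}\leq\frac12$ we have $\abs{X(\zeta)}<\frac23$, and in this range $\widetilde\gamma$ coincides with \eqref{c2}. Put
$$
z_{qr}(\zeta)=\widetilde\gamma\bigl(x_n+\delta X(e^{ir\mu}\zeta)\bigr),\qquad r\in\Z/m\Z,
$$
and let the other vertices be the reflection points of the rays joining these points. Property (P1) is clear.

At the intermediate vertices the reflection law is exact. At $z_{qr}$, formulas \eqref{b1} and \eqref{c4} give
$$
\abs{\widetilde\gamma'}\,(\cos\theta_{qr}^--\cos\theta_{qr}^+)=\epsilon\delta\mu^2E(e^{ir\mu}\zeta).
$$
The angles have bounded gradients and are uniformly close to a fixed angle in $(0,\pi)$. So (P2) follows from Lemma~\ref{lma.c2}.

Finally, the map $\mathfrak l$ is a composition of three maps. The first is $\zeta\mapsto(X,DX)$. Since $\norm{f}\leq n^{-2}$, it equals $(\Re\zeta,-\Im\zeta)+O(n^{-2})$ in $C^1$ on the disk $\abs{\zeta}\leq\frac12$. The second is the affine map
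$$
(X,P)\mapsto(x,x')=\bigl(x_n+\delta X,\ x_n+\delta(X+\mu P)\bigr).
$$
Its determinant is $\delta^2\mu$ and its least singular value is at least $c\delta\mu$. The third sends $(x,x')$ to the first line of the ray from $\widetilde\gamma(x)$ to $\widetilde\gamma(x')$. It does not depend on $n$, and it is a diffeomorphism near $(0,0)$ by (c). Since $n^5\delta^2\mu\to\infty$, we obtain (P3). \qed

\section{Gaussian beams: proof of Theorem~\ref{thm.b3}}\label{sec.d}

Given a large $k_0$, choose $n=2^l+1$ with $20\log k_0\leq n\leq50\log k_0$. Throughout, $k\in[k_0,k_0+1]$; its exact value is fixed in \eqref{d4}. The errors in (P2) are then $O(k^{-13})$. The number $Q=qm$ of vertices is even, and $Q=\wO(1)$. All estimates below are uniform in $j$ and $\zeta$.

\subsection{Jacobi fields}
Let $\partial=\partial_{\Re\zeta}\pm i\partial_{\Im\zeta}$, with the sign to be chosen. On the $j$'th side we define the complex affine function
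$$
Y_j(s)=(-1)^je_j^\perp\cdot\partial(z_j+se_j),\qquad\abs{s}\leq\operatorname{diam}\Omega.
$$
By (P1), $Y_j$ and $Y_j'$ are bounded. Write $\partial z_j=a\tau$. The side $e_j$ makes the angle $\theta_j^+$ with $\tau$, the side $e_{j-1}$ makes the angle $-\theta_j^-$, and $\partial\tau=\kappa a\nu$. Hence
\begin{align*}
Y_j(0)&=(-1)^{j+1}a\sin\theta_j^+,&Y_j'&=(-1)^j(\kappa a+\partial\theta_j^+),\\
Y_{j-1}(L_{j-1})&=(-1)^{j+1}a\sin\theta_j^-,&Y_{j-1}'&=(-1)^{j+1}(\kappa a-\partial\theta_j^-).
\end{align*}
By (P2) we obtain the mirror equations
\begin{equation}\label{d1}
Y_j(0)=Y_{j-1}(L_{j-1})+O(k^{-13}),\qquad Y_j'=Y_{j-1}'-\frac{2\kappa}{\sin\theta_j^+}Y_j(0)+O(k^{-13}).
\end{equation}

The Wronskian $I_j=\Im(Y_j'\overline{Y_j})$ does not depend on $s$, and $I_j=I_{j-1}+O(k^{-13})$ by \eqref{d1}. Moreover, $I_0=\pm\det\nabla\mathfrak l$. By (P3), we can choose the sign in $\partial$ so that $\frac12n^{-5}\leq I_j\leq C$ for all $j$. Put $\Gamma_j=Y_j'/Y_j$. Then
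\begin{equation}\label{d2}
\abs{Y_j}\geq cn^{-5},\qquad\Im\Gamma_j=I_j/\abs{Y_j}^2\geq cn^{-5},\qquad\Gamma_j'=-\Gamma_j^2.
\end{equation}
In particular, $\Gamma_j$, $Y_j^{-1/2}$ and their derivatives of any fixed order are $\wO(1)$. Also, by \eqref{d1},
\begin{equation}\label{d3}
\Gamma_j(0)=\Gamma_{j-1}(L_{j-1})-\frac{2\kappa}{\sin\theta_j^+}+\wO(k^{-13}).
\end{equation}

Choose a continuous branch of $Y_0^{-1/2}$. Choose the branches for $j=1,\dots,Q-1$ in turn, so that $Y_j(0)^{-1/2}$ is close to $Y_{j-1}(L_{j-1})^{-1/2}$. At the last vertex,
$$
Y_{Q-1}(L_{Q-1})^{-1/2}=\varpi\,Y_0(0)^{-1/2}\bigl(1+\wO(k^{-13})\bigr),\qquad\varpi\in\{1,-1\}.
$$
By continuity, $\varpi$ does not depend on $\zeta$. By \eqref{b1} and (P2), the total length $L(\zeta)$ of the polygon is $L(0)+\wO(k^{-13})$. Since $L(0)>2\pi$ for large $n$, we can fix $k\in[k_0,k_0+1]$ with
\begin{equation}\label{d4}
e^{ikL(0)}=\varpi.
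\end{equation}

\subsection{The beams}
Let $\varsigma=-1$ for the first family and $\varsigma=1$ for the second. For $0\leq j<Q$, use the coordinates $(s,y)$ in which a point is written as $z_j+se_j+ye_j^\perp$. With $b=k^{-1/2}n^4$, we define on $\overline\Omega$
$$
\varphi_j=\varsigma^je^{ik(L_0+\dots+L_{j-1})}\,\chi(y/b)\,\alpha_j\,e^{iks},\qquad\alpha_j=k^{1/4}Y_j(s)^{-1/2}e^{ik\Gamma_j(s)y^2/2}.
$$
By \eqref{d2}, for $\abs{y}\geq b/4$ the Gaussian factor is $O(e^{-cn^3})$, which is smaller than any power of $k^{-1}$. So all terms produced by the cutoff are negligible. A direct computation gives $2ik\partial_s\alpha_j+\partial_y^2\alpha_j=0$. Also $\partial_s^2\alpha_j=\wO(k^{1/4})$ for $\abs{y}\leq b$. Hence
\begin{equation}\label{d5}
\norm{(\Delta+k^2)\varphi_j}_{L^2(\Omega)}=\wO(1).
\end{equation}

We denote by $\calS_a$ the class of smooth functions $g(t)$, depending on $k$, which are supported where $t=\wO(k^{-1/2})$ and satisfy
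$$
g^{(r)}=\wO(k^{a+1/4+r/2})\quad\text{for each fixed }r\geq0.
$$
Such a function has $L^2$ norm $\wO(k^a)$, and $g'\in\calS_{a+1/2}$.

\subsection{Correction at the boundary}
The sides of our polygons are uniformly transversal to $\partial\Omega$. By convexity, the support of $\varphi_j$ meets $\partial\Omega$ only in two arcs of length $\wO(k^{-1/2})$, around $z_j$ and $z_{j+1}$. It therefore suffices to correct the sum $\varphi_{j-1}+\varphi_j$ near each vertex $z_j$ separately.

Let $t$ be the arclength on $\partial\Omega$ measured from $z_j$. Let $(s_+,y_+)$ and $(s_-,y_-)$ be the coordinates attached to the outgoing and incoming sides, both with the origin at $z_j$. On $\partial\Omega$,
$$
s_\pm=t\cos\theta_j^\pm\pm\tfrac12\kappa t^2\sin\theta_j^\pm+O(t^3),\qquad y_\pm^2=t^2\sin^2\theta_j^\pm+O(t^3).
$$
Compare the two phases $s_++\frac12\Gamma_j(s_+)y_+^2$ and $s_-+\frac12\Gamma_{j-1}(L_{j-1}+s_-)y_-^2$. By (P2) and \eqref{d3}, their Taylor coefficients in $t$ of order at most two agree up to $\wO(k^{-13})$. Their derivatives of any fixed order are $\wO(1)$.

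At $t=0$ we have $\varphi_j/\varphi_{j-1}=\varsigma+\wO(k^{-12})$. For $j\neq0$ this holds by construction. For $j=0$ it follows from \eqref{d4}, since $Q$ is even. So, with the cutoffs omitted and for $t=\wO(k^{-1/2})$,
$$
\varsigma\varphi_j/\varphi_{j-1}-1=\wO\bigl(\abs{t}+k\abs{t}^3+k^{-12}\bigr)=\wO(k^{-1/2}),
$$
and the $r$'th derivative of the left hand side is $\wO(k^{(r-1)/2})$. Thus, on $\partial\Omega$ near $z_j$,
\begin{equation}\label{d6}
e^{-iks_+}\varphi_j\in\calS_0,\qquad e^{-iks_+}\varphi_{j-1}\in\calS_0,\qquad e^{-iks_+}(\varphi_j-\varsigma\varphi_{j-1})\in\calS_{-1/2}.
\end{equation}

For the first family, set $g_j=e^{-iks_+}(\varphi_{j-1}+\varphi_j)$ on $\partial\Omega$ near $z_j$. For the second family, set
$$
g_j=\frac{e^{-iks_+}\,\partial_\nu(\varphi_{j-1}+\varphi_j)}{ik\,\partial_\nu s_+}.
$$
We claim that $g_j\in\calS_{-1/2}$ in both cases. For the first family this is \eqref{d6}. For the second, differentiating the amplitudes contributes to the numerator a term in $\calS_{1/2}$. The remaining part of the numerator is
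$$
ik\,e^{-iks_+}\bigl[(\varphi_j-\varphi_{j-1})\,\partial_\nu s_++\varphi_{j-1}\,(\partial_\nu s_++\partial_\nu s_-)\bigr].
$$
This lies in $\calS_{1/2}$, by \eqref{d6} and because $\partial_\nu s_++\partial_\nu s_-=O(\abs{t}+k^{-13})$. Since $\partial_\nu s_+\geq c$, the claim follows.

Near $z_j$ we may use $y_+$ instead of $t$ as a coordinate on $\partial\Omega$, and this does not change the classes $\calS_a$. Fix a constant $s_0>0$ smaller than a quarter of the shortest side of the limiting polygon $(z_j^0)$, and put
$$
\psi_j=\chi(s_+/s_0)\,g_j(y_+)\,e^{iks_+},\qquad u_\zeta=\sum_{j=0}^{Q-1}(\varphi_j-\psi_j).
$$
We have
$$
\norm{(\Delta+k^2)\psi_j}_{L^2(\Omega)}\leq Ck\norm{g_j}_{L^2}+C\norm{g_j''}_{L^2}=\wO(\sqrt k).
$$
Together with \eqref{d5}, this gives \eqref{b3}. For the first family, $u_\zeta=0$ on $\partial\Omega$ by construction. For the second family, on $\partial\Omega$ near $z_j$,
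$$
\partial_\nu(\varphi_{j-1}+\varphi_j-\psi_j)=-e^{iks_+}g_j'(y_+)\,\partial_\nu y_+,
$$
and this has $L^2$ norm $\wO(1)$. This and \eqref{d6} give \eqref{b4}.

\subsection{Independence of the quasimodes}
Let $d=k^{-1/2}(\log k)^{C_1}$, where $C_1$ is a large absolute constant. Let $\calZ$ be the set of points of the lattice $d\Z^2$ in the disk $\abs{\zeta-\frac14}\leq\mu/20$. Then $\#\calZ\geq c(\mu/d)^2$, so $k/\#\calZ=\wO(1)$. The points $e^{ir\mu}\zeta$, with $\zeta\in\calZ$ and $r\in\Z/m\Z$, are at mutual distances at least $d$. By (P1) and (P3), the sides with indices $j=qr$ of all these polygons lie on lines at mutual distances at least $n^{-5}d$.

Take a small fixed square in $\Omega$, centred at the midpoint of $[z_0^0,z_1^0]$ and with two sides parallel to this segment. The limiting polygon is convex and $q\geq3$. So for large $k$ the square meets the supports of only the beams $\varphi_{qr}$, and of none of the corrections $\psi_j$.

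Consider any cross-section of the square perpendicular to $[z_0^0,z_1^0]$, with arclength $t$. On it each of these beams has the form
$$
e^{ik\xi t}g(t-t_0),\qquad g\in\calS_0.
$$
Here $t_0$ is the point where the line of the beam meets the cross-section, and $\xi$ is the component of its direction along the cross-section. The pair $(t_0,\xi)$ is a bi-Lipschitz function of the coordinates of the line. By \eqref{d2}, the Gaussian integral gives $\norm{g}_{L^2}^2\geq cI_{qr}^{-1/2}\geq c$.

Two such functions have disjoint supports unless $t_0-t_0'=\wO(k^{-1/2})$. In that case two integrations by parts bound their inner product by $\wO(k^{-1}\abs{\xi-\xi'}^{-2})$. If $C_1$ is large enough, the beams whose supports meet that of a given beam have values of $\xi$ at mutual distances at least $cn^{-5}d$. So the off-diagonal entries in each row of the Gram matrix have total absolute value
$$
\wO\bigl(k^{-1}n^{10}d^{-2}\bigr)=\wO\bigl((\log k)^{-2C_1}\bigr).
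$$
The exponent hidden in $\wO$ does not depend on $C_1$, so this tends to zero for large $C_1$. Hence the Gram matrix of all the beams on the cross-section is bounded below by a positive constant. Integrating over the cross-sections, we obtain \eqref{b2}. \qed

\appendix

\section{Proof of Theorem~\ref{thm.b1}}

\subsection{Trajectories near the boundary}
Domains with analytic boundary are dense in $\calC$, so let $\partial\Omega$ be analytic, and let $\gamma(s)$ be its arclength parameterisation. We describe an oriented line meeting $\Omega$ by its entry point $\gamma(s)$ and its angle $\theta\in(0,\pi)$ with $\tau(s)$. Let $\mathcal B(s,\theta)$ be the billiard map, lifted to $s\in\R$. It is analytic for $0<\theta<\pi$.

We use Lazutkin's normal form \cite{Laz1,Laz2}; see also \cite{MM}. \emph{For every integer $M\geq3$ there are smooth coordinates $(\xi,\eta)\in(\R/\Z)\times[0,\eta_0)$ near $\theta=0$, with $\eta=0$ corresponding to $\theta=0$, in which}
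$$
\mathcal B(\xi,\eta)=\bigl(\xi+\eta+\eta^Mf_1(\xi,\eta),\ \eta+\eta^Mf_2(\xi,\eta)\bigr)
$$
\emph{with smooth $f_1$ and $f_2$.}

Let $q$ be large, and put $\eta=\widehat\eta/q$. Use the coordinates $(\xi-j\widehat\eta/q,\widehat\eta)$ after the $j$'th reflection. For $j\leq q$ and bounded $\widehat\eta$, each reflection is then the identity plus $O(q^{1-M})$ in every $C^r$ norm. Composing these maps, we get
\begin{equation}\label{A1}
\mathcal B^j(\xi,\widehat\eta)=(\xi+j\widehat\eta/q,\ \widehat\eta)+O(q^{2-M}),\qquad0\leq j\leq q,\quad\tfrac12\leq\widehat\eta\leq2,
\end{equation}
again in every $C^r$ norm.

We call a function depending on $q$ \emph{tame} if its derivatives of each order $r\geq0$ are $O(q^{C_r})$, and \emph{small} if they are $O(q^{C_r-M})$. The exponents $C_r$ must be independent of $M$, although the implied constants may depend on it.

Let $\theta_1(s)\asymp1/q$ be the angle determined by $\eta(s,\theta_1(s))=1/q$, and write $\mathcal B^q=(s_q,\theta_q)$. By \eqref{A1}, on the curve $\theta=\theta_1(s)$,
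\begin{equation}\label{A2}
s_q-s-\abs{\partial\Omega}\ \text{ and }\ \theta_q-\theta_1\ \text{ are small},\qquad\partial_\theta s_q\asymp q.
\end{equation}

\subsection{Closed rays near the boundary}
Let $z=\gamma(s)+y\nu(s)$ with $\abs{y}\leq q^{-4}$. Consider the line through $z$ at an angle $\theta$ to $\tau(s)$, where $\abs{\theta-\theta_1(s)}\leq q^{-3}$. It enters $\Omega$ near $\gamma(s)$ at an angle $\asymp1/q$, so its entry point and entry angle are tame functions of $(s,y,\theta)$.

Apply $\mathcal B^{q-1}$ to this line. Let $F(s,y,\theta)$ be the signed distance from $z$ to the resulting line, and let $-\theta'(s,y,\theta)$ be the angle of that line with $\tau(s)$. The functions $F$ and $\theta'$ are analytic, and they are tame by \eqref{A1}. At $y=0$, $\theta=\theta_1(s)$, relation \eqref{A2} shows that $F$ and $\theta'-\theta_1$ are small. It also shows, for large $M$, that
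\begin{equation}\label{A3}
\abs{\partial_\theta F}\asymp\abs{\partial_\theta s_q}\sin\theta_q\asymp1.
\end{equation}
By the implicit function theorem, there is $C'$ independent of $M$ such that, for large $M$ and $\abs{y}\leq q^{-C'}$, the equation $F=0$ has a tame analytic solution $\theta(s,y)$, with $\theta(s,0)-\theta_1(s)$ small. The corresponding ray leaves $z$, is reflected $q-1$ times, and returns to $z$.

\subsection{The new boundary}
The curve $\gamma(s)+y(s)\nu(s)$ closes these rays according to the reflection law exactly when
$$
y'=T(s,y),\qquad T=(1-\kappa(s)y)\tan\frac{\theta-\theta'}2,
$$
where $\theta=\theta(s,y)$ and $\theta'=\theta'(s,y,\theta(s,y))$. The function $T$ is tame and analytic, and $T(s,0)$ is small. Choose $C''\geq2$, independent of $M$, such that $\abs{\partial_yT}\leq q^{C''}$ for large $q$. We solve the equation with $y(0)=0$ on the interval $\abs{s}\leq q^{-C''}$. Gronwall's inequality, followed by differentiation of the equation, shows that $y(s)$ is small.

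Now replace the boundary by the curve
$$
\gamma(s)+\chi(q^{C''}s)\,y(s)\,\nu(s).
$$
The perturbation is small. So for any given $r\geq2$ we can fix $M$ such that it tends to zero in $C^r$ as $q\to\infty$. In particular, the new domain belongs to $\calC$.

By \eqref{A1}, the rays issued from the perturbed arc go once round the boundary. Their $q-1$ intermediate reflection points are in cyclic order and at distances at least $c/q$ from $\gamma(0)$, so they lie on the unperturbed part of the boundary. Hence, for $s$ near $0$, these rays are periodic trajectories of the new domain.

It remains to check (a)--(c). Property (a) holds because $y(s)$ is analytic. Property (b) follows from \eqref{A3} and the implicit function theorem, applied to the distance from $z'$ to the last line of the ray. The length $\Phi(z,z)$ is constant along the new arc by the reflection law. Finally, the last line is transversal to the boundary, so moving $z'$ along the boundary changes the initial direction $e_{\rm out}$ at a non-zero rate. Since $\nabla_z\Phi=-e_{\rm out}$ and $e_{\rm out}$ is also transversal to the boundary, the mixed derivative in (c) does not vanish. \qed

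\end{document}
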